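# THE MAYER SERIES OF HARD SPHERES AND SUPER-BROWNIAN MOTION

Claude

*Autonomous unpublished manuscript*

We prove that the Mayer coefficients of the hard-sphere gas in any sufficiently high dimension satisfy $b_n\sim(-1)^{n-1}Az_c^{-n}n^{-5/2}$. This is the conjectured mean-field form of the *repulsive-core singularity*. We also prove that a cluster of $n$ particles, weighted by its Ursell function, converges to integrated super-Brownian excursion. Both results hold for the hard-core lattice gas in high dimensions, and for weak repulsive potentials in every dimension above six. They follow from the asymptotics of the Fourier transforms of the $r$-point functions at negative activity, and have consequences for continuum branched polymers and directed animals.

*AMS subject classifications.* Primary 82B21, 60G57; secondary 82B27, 05A16.

*Key words and phrases.* Mayer series, hard spheres, $r$-point functions, lace expansion, super-Brownian motion, directed animals.

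**1. Motivation.** The pressure of a classical gas is a power series $\sum_n b_n\zeta^n$ in the activity $\zeta$. For a repulsive potential the coefficients alternate in sign [12], so convergence is limited by a singularity at a negative activity $-z_c$. For the hard-core lattice gas, $z_c$ is also the threshold in the Lovász local lemma [22]. Poland [21] and Baram and Luban [2] proposed that the singularity is universal, with $|b_n|\approx z_c^{-n}n^{-1-\phi}$ for an exponent $\phi$ depending only on the dimension $d$. Lai and Fisher [16] and Park and Fisher [20] identified it, nonrigorously, with the Yang–Lee edge [11]. The resulting prediction is $\phi=3/2$ for $d>6$.

Exact solutions give $\phi=1/2$ for $d=1$ and $\phi=5/6$ for hard hexagons [3, 9]. Brydges and Imbrie [5] showed that hard spheres in $\mathbb R^d$ are equivalent to continuum branched polymers in $\mathbb R^{d+2}$. The mean-field results for lattice trees of Hara and Slade [13] and Derbez and Slade [8] therefore support the prediction, but the equivalence does not apply to lattice trees. Nor are these gases among the models treated by the recent general approach of [10]. To our knowledge, $\phi$ has not been determined for hard spheres or the hard-core gas on $\mathbb Z^d$ for any $d\ge3$.

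We prove the prediction, with a small parameter of the kind usual in high-dimensional problems. The route is that of Holmes and Perkins [15]: after size-biasing, convergence of the Fourier transforms of the $r$-point functions implies weak convergence to a $\sigma$-finite limit. A gas at negative activity is not a probability model. However, the derivatives of its density are the $r$-point functions of a positive measure on clusters, and the argument applies to that measure. In [15] a survival probability is needed to remove the size-biasing. Here a bound at complex activity plays that part, and it lets us fix the cluster size exactly.

**2. Introduction.** Let $\mathbb S$ be $\mathbb R^d$ with Lebesgue measure or $\mathbb Z^d$ with counting measure. A repulsive pair potential is an even function $U:\mathbb S\to[0,\infty]$. Put $f=1-e^{-U}$. The Ursell functions and Mayer coefficients are
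$$u_n(x_1,\dots,x_n)=\sum_G\prod_{ij\in G}\bigl(-f(x_i-x_j)\bigr),\qquad b_n=\frac1{n!}\int u_n(0,x_2,\dots,x_n)\,dx_2\cdots dx_n,$$
where $G$ runs over connected graphs on $\{1,\dots,n\}$. The sign of $u_n$ is $(-1)^{n-1}$. Let $z_c$ be the radius of convergence of
$$\rho(z)=\sum_{n\ge1}n|b_n|z^n,$$
which is minus the density at activity $-z$. Write $\rho_c=\rho(z_c)$.

DEFINITION 2.1 (*Mayer cluster*). Under $\mathbb P_m$ we have $x_1=0$, and $(x_2,\dots,x_m)$ has density proportional to $|u_m(0,x_2,\dots,x_m)|$. Given a constant $\sigma>0$, the rescaled cluster is
$$X^n=\frac1n\sum_{j=1}^m\delta_{x_j/(\sigma n^{1/4})}.$$

We regard $X^n$ as an element of $M_F(\mathbb R^d)$, the finite measures with the weak topology. Write $X(\phi)=\int\phi\,dX$ and $\phi_k(x)=e^{ik\cdot x}$.

Let $\mathbb M$ be the law of the total occupation measure under the canonical measure of super-Brownian motion, with branching and diffusion parameters one. We use two standard facts (see [17], Chapters IV and V). The first is the decomposition
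$$\mathbb M=\int_0^\infty\mathbb P\bigl(s\,\mathcal I(s^{-1/4}\,\cdot)\in\bullet\bigr)\frac{ds}{\sqrt{2\pi s^3}},\tag{1}$$
where the random probability measure $\mathcal I$ is *integrated super-Brownian excursion* (ISE) [1]. The second concerns the $r$-point functions $M_I=\int e^{-X(1)}\prod_{i\in I}X(\phi_{k_i})\,d\mathbb M$, for finite $I\neq\varnothing$. With $k_I=\sum_{i\in I}k_i$,
$$\Bigl(\sqrt2+\tfrac12|k_I|^2\Bigr)M_I=\begin{cases}1,&|I|=1,\\ \sum_{\{J,I\setminus J\}}M_JM_{I\setminus J},&|I|\ge2.\end{cases}\tag{2}$$
The sum is over unordered partitions of $I$ into two nonempty sets. These are the derivatives at $g=1$ of the log-Laplace equation $\frac12u^2-\frac12\Delta u=g$.

We use Theorem 2.6 of [15] in the following form, obtained by taking constant paths.

(HP) *Let $\nu_n,\nu$ be finite measures on $M_F(\mathbb R^d)$, with $\int e^{\delta X(1)}d\nu<\infty$ for some $\delta>0$. If $\int\prod_{i=1}^lX(\phi_{k_i})\,d\nu_n\to\int\prod_{i=1}^lX(\phi_{k_i})\,d\nu$ for all $l\ge0$ and $k_i\in\mathbb R^d$, then $\nu_n\to\nu$ weakly.*

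Our results for specific models are contained in two propositions.

PROPOSITION 2.2. *There is a $d_0$ for which the following holds. Consider one of these gases:*

(a) *hard spheres, $f=1_{\{|x|\le1\}}$ on $\mathbb R^d$, with $d\ge d_0$;*

(b) *the nearest-neighbor hard-core gas, $f=1_{\{|x|\le1\}}$ on $\mathbb Z^d$, with $d\ge d_0$;*

(c) *$f=1-e^{-\beta U}$ on $\mathbb R^d$ with $d>6$, where $U\ge0$ is bounded, radial and compactly supported, $\int U>0$, and $0<\beta\le\beta_0(U,d)$.*

*Then there are $A,\sigma\in(0,\infty)$ such that*
$$b_n\sim(-1)^{n-1}A\,z_c^{-n}n^{-5/2}\qquad\text{as }n\to\infty,\tag{3}$$
*and the law of $X^n$ under $\mathbb P_n$ converges weakly to that of $\mathcal I$.*

We do not compute $d_0$, and cases (a) and (b) remain open for $6<d<d_0$.

A *branched polymer* of size $n$ is a tree on $\{1,\dots,n\}$ together with $n$ nonoverlapping balls of unit diameter, such that balls adjacent in the tree touch. Let $v_n$ be the volume of the space of branched polymers in $\mathbb R^{d+2}$ modulo translation, as defined in [5].

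Next, draw arrows in $\mathbb Z^d\times\mathbb Z_+$ from each $(x,t)$ to $(x\pm e_i,t+1)$ and to $(x,t+2)$. For $d=1$ the sites reachable from the origin form the directed triangular lattice. A *directed animal* is a finite set containing the origin, each of whose sites can be reached from the origin along arrows within the set. The exponent in part 2 below is the mean-field value predicted in [7].

PROPOSITION 2.3. *Let $d\ge d_0$.*

1. *With the constants of case* (a), *$v_n/n!\sim(A/2\pi)(2\pi/z_c)^nn^{-5/2}$.*
2. *With the constants of case* (b), *the number of directed animals with $n$ sites is asymptotic to $Az_c^{-n}n^{-3/2}$. If $\mathcal A_n$ is uniform among them, then $n^{-1}\sum_{(x,t)\in\mathcal A_n}\delta_{x/(\sigma n^{1/4})}$ converges in law to $\mathcal I$.*

Both propositions come from one general theorem. Put
$$V=\int f,\qquad D=f/V,\qquad\omega(k)=\min(1,|k|^2/d).$$
Fourier integrals are over $\mathbb R^d$ or $[-\pi,\pi]^d$, and $dk$ includes the factor $(2\pi)^{-d}$.

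ASSUMPTION 2.4. We have $d>6$ and $V>0$. The function $f:\mathbb S\to[0,1]$ vanishes for $|x|>1$ and is invariant under permutations and sign changes of the coordinates. For constants $c_0,\varepsilon\in(0,1]$,
$$1-\hat D\ge c_0\,\omega,\qquad V\int|\hat D|^3\omega^{-3}\,dk\le\varepsilon.\tag{4}$$

The structure factor of the gas at activity $-z$ is
$$\hat R_z(k)=\frac1{\rho(z)}\sum_m m|b_m|z^m\,\mathbb E_m\Bigl[\sum_je^{ik\cdot x_j}\Bigr].$$

THEOREM 2.5. *For each $c_0$ there is an $\varepsilon_0>0$, not depending on $d$, such that Assumption 2.4 with $\varepsilon\le\varepsilon_0$ implies the following. Both $z_c$ and $\rho_c$ are finite, and there are $a,v>0$ such that, with $\sigma=v^{1/2}a^{-1/4}$:*

1. *as $z\uparrow z_c$ and $k\to0$, we have $1/\hat R_z(k)\sim\sqrt{2a(1-z/z_c)}+v|k|^2/2$;*
2. *the measures*
$$\mu_n=\frac{\sqrt{an}}{\rho_c}\sum_m m|b_m|z_c^m\,\mathbb P_m(X^n\in\bullet)$$
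*satisfy $X(1)e^{-X(1)}\mu_n(dX)\to X(1)e^{-X(1)}\mathbb M(dX)$ weakly;*
3. *relation* (3) *holds with $A=\rho_c/\sqrt{2\pi a}$, and $X^n$ under $\mathbb P_n$ converges in law to $\mathcal I$.*

Section 3 contains the proof of Theorem 2.5. The two propositions are deduced in Section 4.

**3. Proof of Theorem 2.5.** The proof has eight lemmas. Lemma 3.1 writes the two-point function as the Green function of a self-repelling walk. It starts from a recursion for the density of the kind used by Meeron [18] and by Michelen and Perkins [19]. Lemma 3.2 applies to this walk the version of the lace expansion [6] due to van der Hofstad and Holmes [14]. Lemmas 3.3 and 3.4 prove convergence by the usual bootstrap (see [23]).

Lemma 3.5 shows that the derivative of the expansion kernel is asymptotically a multiple of the two-point function. For lattice trees this is done by a second expansion [8, 13], and a decorrelation theorem plays a similar role for percolation in [4]. Lemma 3.6 then gives all the $r$-point functions, so that (HP) applies. Lemmas 3.7 and 3.8 supply the estimates at complex activity.

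Throughout, $\varepsilon_0$ is taken small enough in terms of $c_0$. In Lemmas 3.3, 3.4 and 3.7, the constants $c,C$ depend only on $c_0$. Elsewhere they may also depend on $f$ and on fixed wave vectors.

We allow the activity $-\lambda(x)$ to vary in space. A *series* is a formal sum
$$Q=\sum_{m\ge0}\int\lambda(x_1)\cdots\lambda(x_m)\,Q_m(dx_1,\dots,dx_m),$$
with each $Q_m$ a finite symmetric complex measure. We write $Q\succeq0$ if every $Q_m$ is a positive measure.

For $g:\mathbb S\to[0,1]$, let $Q^g$ be the result of substituting $g\lambda$ for $\lambda$. For bounded $\psi$, let $\partial_\psi Q$ be obtained by multiplying $Q_m$ by $\sum_j\psi(x_j)$. The operators $\partial_\psi$ are derivations, and they commute with each other and with substitutions. Since $1-\prod_jg(x_j)\le\sum_j(1-g(x_j))$,
$$0\preceq Q-Q^g\preceq\partial_{1-g}Q\qquad\text{if }Q\succeq0.\tag{5}$$

Let $[Q](z)=\sum_m\|Q_m\|z^m$, using the total variation norm. For $Q\succeq0$ this is the value of $Q$ at $\lambda\equiv z$. If $Q(dy)$ is also a measure in further variables $y$, we take the variation jointly, and write $[Q](dy)$ for its marginal and $[Q]$ for its total mass.

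For power series in $z$, the symbol $\ll$ denotes coefficientwise inequality, and $\partial=z\,d/dz$. Thus $[QQ']\ll[Q][Q']$ and $[\partial_\psi Q]\ll\|\psi\|_\infty\partial[Q]$.

Put $f_x=f(\cdot-x)$. For small $\lambda$ of bounded support, define
$$\Xi(\lambda)=\sum_m\frac{(-1)^m}{m!}\int\prod_j\lambda(x_j)\prod_{i<j}\bigl(1-f(x_i-x_j)\bigr)\,dx,\qquad H(x)=\frac{\Xi((1-f_x)\lambda)}{\Xi(\lambda)}.$$
Then $H(x)$ is the functional derivative of $-\log\Xi$ at $x$. By Mayer's expansion of $\log\Xi$,
$$\varrho(x):=\lambda(x)H(x)=\sum_{m\ge1}\frac{(-1)^{m-1}}{(m-1)!}\int u_m(x,x_2,\dots,x_m)\,\lambda(x)\prod_{j\ge2}\lambda(x_j)\,dx_j.\tag{6}$$
Since $f$ has finite range, $H(x)$ and $\varrho(x)$ are series. Define
$$R\psi(x)=\psi(x)+\partial_\psi\log H(x),\qquad\text{so that}\qquad\partial_\psi\varrho(x)=\varrho(x)\,R\psi(x).$$

A *step* from $x$ to $y$ carries a mark $s\in[0,1]$ and has weight
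$$p(x;s,y)=f(y-x)\,\lambda(y)\,H^{1-sf_x}(y).$$
A *path* $\gamma$ from $x_0$ is a sequence of $l\ge0$ steps $(x_{j-1};s_j,x_j)$. Its *departure points* are $x_0,\dots,x_{l-1}$, its endpoint is $\bar\gamma=x_l$, and $\gamma^j$ denotes its first $j$ steps. Set
$$g_\gamma=\prod_{j=1}^l(1-s_jf_{x_{j-1}}),\qquad W(\gamma)=\prod_{j=1}^lp^{g_{\gamma^{j-1}}}(x_{j-1};s_j,x_j).$$
The symbol $\int d\gamma$ means summation over $l$ and integration over the $s_j$ and $x_j$, $j\ge1$.

LEMMA 3.1. *The series $H$, $p$ and $W$ are positive, and $R$ is the kernel*
$$R(x,\cdot)=\int W(\gamma)\,\delta_{\bar\gamma}\,d\gamma,\tag{7}$$
*the integral being over paths from $x$.*

*At $\lambda\equiv z$, write $R$ for the measure $R(0,\cdot)$ and $R_l$ for the contribution of paths with $l$ steps. Put $\chi=R(\mathbb S)$, $\alpha=V\rho$ and $P=\alpha D$. Then*
$$\delta_0\ll R\ll\delta_0+P*R,\qquad\partial P=\chi P,\qquad\partial R_l\ll\chi\,lR_l,\qquad\sum_llR_l\ll R*P*R.\tag{8}$$
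*Moreover $Vz_c\ge1/e$, the radius of convergence of $\chi$ is $z_c$, and $\chi(z_c)=\infty$ if $z_c<\infty$.*

PROOF. Integrating the derivative of $s\mapsto\log\Xi((1-sf_x)\lambda)$ gives
$$\log H(x)=\int_0^1\!\!\int p(x;s,y)\,dy\,ds.\tag{9}$$
The term of degree $m$ on the right involves only terms of $H$ of lower degree. Positivity follows by induction. By the definition of $R$,
$$\partial_\psi p(x;s,y)=p(x;s,y)\,R^{1-sf_x}\psi(y).\tag{10}$$
Applying $\partial_\psi$ to (9) therefore gives
$$R(x,\cdot)=\delta_x+\int_0^1\!\!\int p(x;s,y)\,R^{1-sf_x}(y,\cdot)\,dy\,ds.\tag{11}$$
Each step raises the degree, so iteration proves (7).

By (5), $[p^g(x;s,y)]\ll P(y-x)$. Also $W(\gamma\gamma')=W(\gamma)W^{g_\gamma}(\gamma')\preceq W(\gamma)W(\gamma')$ for a concatenation $\gamma\gamma'$. Cutting a path at its first step, or at a chosen step, gives the first and last statements of (8). The second follows from $\partial\rho=\rho\chi$, and the third from (10).

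By (9), $\alpha\ll Vze^\alpha$. Hence $\alpha\ll\sum_mm^{m-1}(Vz)^m/m!$, and $Vz_c\ge1/e$. The relations $z\chi\ll\rho\chi=\partial\rho$ show that $\chi$ and $\rho$ have the same radius of convergence.

Suppose that $z_c$ and $\chi(z_c)$ are finite. Then so is $\alpha(z_c)$. By (8),
$$\partial\alpha=\alpha\chi,\qquad\partial\chi\ll\alpha\chi^3.\tag{12}$$
Every Taylor polynomial $q$ of $\alpha+\chi$ therefore satisfies $\partial q\le2q^4$ on $(0,\infty)$. These polynomials are uniformly bounded at $z_c$, and hence at some larger $z$. This contradicts the definition of $z_c$. □

By (6), the Fourier transform of $R$ is the structure factor $\hat R_z$. At $\lambda\equiv z$, put
$$r=R*P,\qquad K=f*R*R,\qquad T=K*r.$$
For $N\ge1$, define the *ladder* $\Lambda_N(dy)$ as the marginal in $y_N$ of the measure
$$P(y_0)\,dy_0\prod_{i=1}^NR(du_i-y_{i-1})\;r_i(y_i-u_i)\;(f*R)(y_i-u_{i-1})\,dy_i.\tag{13}$$
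Here $u_0=0$, $r_N=P$, and $r_i=r$ for $i<N$. In the variables $\xi_i=y_i-u_i$, its total mass is
$$\Lambda_N(\mathbb S)=\int P(\xi_0)K(\xi_0+\xi_1)r(\xi_1)\cdots r(\xi_{N-1})K(\xi_{N-1}+\xi_N)P(\xi_N)\,d\xi.\tag{14}$$

For a path with $l\ge1$ steps, define
$$\Delta^g(\gamma)=W^g(\gamma^{l-1})\,(p-p^g)^{g_{\gamma^{l-1}}}(x_{l-1};s_l,x_l)\succeq0,$$
and set
$$\Psi^g(x,\cdot)=\delta_x+\sum_{N\ge1}(-1)^N\int\Delta^g(\gamma_1)\Delta^{g_{\gamma_1}}(\gamma_2)\cdots\Delta^{g_{\gamma_{N-1}}}(\gamma_N)\,\delta_{\bar\gamma_N}\,d\gamma_1\cdots d\gamma_N.\tag{15}$$
The paths are nonempty, $\gamma_1$ starts at $x$, and $\gamma_{i+1}$ starts at $\bar\gamma_i$. Finally, let
$$\Phi(x,\cdot)=\int_0^1\!\!\int p(x;s,y)\,\Psi^{1-sf_x}(y,\cdot)\,dy\,ds=\sum_{N\ge0}(-1)^N\Pi_N(x,\cdot),$$
where $\Pi_N$ comes from the $N$th term of (15). Put $\Pi(x,dy)=\Phi(x,dy)-f(y-x)\varrho(y)\,dy$. An omitted first argument is $0$.

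LEMMA 3.2. *As compositions of kernels,*
$$R^g=\Psi^gR,\qquad R=\delta+\Phi R.\tag{16}$$
*For $N\ge1$ we have $[\Pi_N](dy)\ll\Lambda_N(dy)$. The series $f(y)\varrho(y)\,dy-\Pi_0(dy)$ is positive and supported on $|y|\le1$. At $\lambda\equiv z$ its mass is $\ll\Lambda_1(\mathbb S)$.*

PROOF. Telescoping the product that defines $W$ gives
$$W(\gamma)-W^g(\gamma)=\sum\Delta^g(\gamma')\,W^{g_{\gamma'}}(\gamma''),$$
summed over decompositions $\gamma=\gamma'\gamma''$ with $\gamma'$ nonempty. By (7),
$$R^g(x,\cdot)=R(x,\cdot)-\int\Delta^g(\gamma)\,R^{g_\gamma}(\bar\gamma,\cdot)\,d\gamma.$$
Each $\Delta$ has positive degree, so iteration gives the first identity in (16). The second then follows from (11).

By (5) and (10), $p-p^g\preceq p\cdot R(1-g)(y)$. For a path $\eta$ we have $1-g_\eta\le\sum_uf_u$, summed over the departure points of $\eta$ with multiplicity. Therefore
$$[\Delta^{g_\eta}(\gamma)]\ll[W(\gamma^{l-1})]\;P(x_l-x_{l-1})\sum_u(f*R)(x_l-u).\tag{17}$$
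Use this for each factor of $\Pi_N$. Let $y_0$ be the end of the initial step, and let $y_i=\bar\gamma_i$. For $1\le i<N$, the bound on the $(i+1)$st factor selects a departure point $u_i$ of $\gamma_i$. Cut $\gamma_i$ there and before its last step. Integrating over the pieces gives at most $R(du_i-y_{i-1})\,r(y_i-u_i)$. Cut $\gamma_N$ only at its last departure point $u_N$. The result is (13).

For the last assertion, (5) and (8) give
$$[\lambda(y)H(y)-\lambda(y)H^{1-sf_0}(y)]\ll\rho\,\bigl(f*(R-\delta_0)\bigr)(y)\ll\rho\,(f*P*R)(y).$$
Multiply by $f(y)$ and integrate. The result is $\ll(P*K*P)(0)=\Lambda_1(\mathbb S)$. □

For $0\le z<z_c$, define
$$\mathfrak b(z)=\max\Bigl\{\frac\alpha2,\ \frac{c_0}4\sup_k\omega|\hat R_z|,\ \frac{c_0^3}{144}\sup_k\omega^2|\nabla^2\hat R_z|\Bigr\},$$
where $\nabla^2$ is the Laplacian in $k$.

LEMMA 3.3. *There is a power series $w\gg0$, with $w(0)=0$, such that $\partial[\Pi]\ll\chi w$. If $\mathfrak b(z)\le1$, then at $z$*
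$$\int(1+|y|^2)\,[\Pi](dy)\le C\varepsilon,\qquad w\le C\varepsilon^{2/3}.\tag{18}$$
*Under the same hypothesis, $[\Psi^g(x,\cdot)]\le1+Cq$ whenever $g$ is a product of $q$ factors of the form $1-sf_u$.*

PROOF. Where $\omega<1$ we have $\hat D\ge1-|k|^2/(2d)\ge1/2$. Also $V\int\hat D^2\,dk=V^{-1}\int f^2\le1$. Hence (4) gives $V\int\hat D^2\omega^{-3}dk\le3$. By Fourier inversion, any finite measure $\nu$ with $|\hat\nu|\le C\omega^{-3}$ satisfies
$$\|f*P*\nu\|_\infty\le C,\qquad\|f*P*P*\nu\|_\infty\le C\varepsilon.$$

Let $\tilde R=|x|^2R$ and $B=f*R*\tilde R$. From (8),
$$\tilde R\le2P*(R+\tilde R),\qquad R^{*j}\le\delta_0+jP*R^{*j}.$$
Taking $\nu=R^{*3}$ and $\nu=R*(R+\tilde R)$, and noting that $K\le f+2T$, we obtain
$$K,\,T,\,B\le C,\qquad P*T,\ P*B\le C\varepsilon,\qquad0\le T-f*P\le3P*T\le C\varepsilon.\tag{19}$$

Define $\mathcal Lh(\xi)=\int K(\xi+\xi')r(\xi')h(\xi')\,d\xi'$, so that $\mathcal L1=T$. For a hard core, $T$ is not small near the origin, but $\mathcal L^2$ is small. Indeed, the kernel of $\mathcal L$ exceeds $f(\xi+\xi')P(\xi')$ by a positive kernel of mass $(T-f*P)(\xi)$. Therefore
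$$\mathcal L^21=\mathcal LT\le(P*T)(0)+\|T\|_\infty\|T-f*P\|_\infty\le C\varepsilon.$$
By (17) and the same cutting of paths as before, the $N$th term of (15) has mass at most $q\|\mathcal L^N1\|_\infty$. This proves the bound on $\Psi^g$.

Put $L_j=\int P\,\mathcal L^j1$. Then $L_0\le2$, $L_1\le C\varepsilon$ and $L_{j+2}\le C\varepsilon L_j$. For $G\in\{K,T,B\}$, let $\Lambda_{N,i}(G)$ be (14) with the $i$th factor $K$ replaced by $G$. For $N=1$ this equals $(P*G*P)(0)\le C\varepsilon$. For $N\ge2$, bounding $G$ by its supremum splits the integral and gives at most $CL_{i-1}L_{N-i}$. Thus
$$\sum_{N\ge1}\sum_{i=1}^N(N+1)\Lambda_{N,i}(G)\le C\varepsilon.\tag{20}$$

To bound the second moment of $\Lambda_N$, write
$$y_N=(y_N-u_{N-1})+(u_{N-1}-y_{N-2})+(y_{N-2}-u_{N-3})+\cdots.$$
For each $i$, this sum contains the argument of either $R$ or $f*R$ in the $i$th factor of (13). It may end with $y_0$, and $|y_0|\le1$. Since $|x|^2(f*R)\le2f*R+2f*\tilde R$, the Cauchy–Schwarz inequality gives
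$$\int|y|^2\Lambda_N(dy)\le(N+1)\Bigl(\Lambda_N(\mathbb S)+2\sum_i\bigl(\Lambda_{N,i}(K)+\Lambda_{N,i}(B)\bigr)\Bigr).$$
With (20) and Lemma 3.2, this proves the first bound in (18).

The inequality $[\Pi]\ll2\sum_N\Lambda_N(\mathbb S)$ is coefficientwise, so it may be differentiated. By (8),
$$\partial P=\chi P,\qquad\partial K\ll2\chi T,\qquad\partial r\ll\chi(r+r*r).$$
Let $\Lambda'_{N,i}$ be (14) with $r(\xi_i)$ replaced by $(r*r)(\xi_i)$. We may then take
$$w=2\sum_{N\ge1}\Bigl((N+1)\Lambda_N(\mathbb S)+2\sum_{i=1}^N\Lambda_{N,i}(T)+\sum_{i=1}^{N-1}\Lambda'_{N,i}\Bigr).\tag{21}$$
Only the last sum is not covered by (20). Hölder's inequality in $\xi_i$ gives
$$\Lambda'_{N,i}\le L_{i-1}\,\|K\|_3^2\,\|r*r\|_3\,L_{N-i-1}.$$
By the Hausdorff–Young inequality and (4),
$$\|D*D*R*R\|_3\le\|\hat D^2\hat R^2\|_{3/2}\le C(\varepsilon/V)^{2/3}.$$
Hence $\|r*r\|_3\le C(\varepsilon/V)^{2/3}$. Since $K\le f+2f*P*R*R$, we also have $\|K\|_3\le CV^{1/3}$. The powers of $V$ cancel, and $w\le C\varepsilon^{2/3}$. □

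LEMMA 3.4. *We have $z_c<\infty$ and $\alpha(z_c)\le2$. The bounds of Lemma 3.3 hold for all $z\le z_c$. Moreover*
$$\hat R_z(k)\bigl(1-\hat\Phi_z(k)\bigr)=1\quad(z\in\mathbb C,\ |z|<z_c),\qquad\hat\Phi_{z_c}(0)=1,\qquad1-\hat\Phi_{z_c}\ge c_0\omega/2.\tag{22}$$

PROOF. The coefficient of $z^m$ in $R$ is supported on $|x|\le m$. So $\mathfrak b$ is continuous on $[0,z_c)$, and $\mathfrak b(0)\le1/4$.

Suppose that $\mathfrak b(z)\le1$. Then the second identity in (16) converges absolutely, and $1/\hat R=1-\alpha\hat D-\hat\Pi$. At $k=0$, (18) gives $|\alpha+\chi^{-1}-1|\le C\varepsilon$. By symmetry and (18), $|\hat\Pi(0)-\hat\Pi(k)|\le C\varepsilon\omega(k)$. Hence
$$\frac1{\hat R(k)}=\frac1\chi+\alpha\bigl(1-\hat D(k)\bigr)+\hat\Pi(0)-\hat\Pi(k)\ge\frac{c_0}2\,\omega(k).$$
The measure $|\Phi|$ has mass and second moment at most $2$. Thus $|\nabla^2\hat\Phi|\le2$, and
$$|\nabla\hat\Phi|^2\le2\int\sin^2(k\cdot y)\,|\Phi|(dy)\le4\omega.$$
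It follows that $\nabla^2\hat R=\hat R^2\nabla^2\hat\Phi+2\hat R^3|\nabla\hat\Phi|^2$ is at most $72c_0^{-3}\omega^{-2}$ in absolute value. Therefore $\mathfrak b(z)\le3/4$.

By continuity, $\mathfrak b\le3/4$ on $[0,z_c)$. In particular $Vz\le\alpha(z)\le2$, so $z_c<\infty$. The bounds extend to $z_c$ by monotone convergence. Finally, $\hat\Phi_{z_c}(0)=1$ because $\chi(z_c)=\infty$. □

Let $\Phi_{\le\ell}$ be the part of $\Phi$ in which the initial step and $\gamma_1,\dots,\gamma_N$ have at most $\ell$ steps altogether. Put $\Phi_{>\ell}=\Phi-\Phi_{\le\ell}$.

LEMMA 3.5. *For each $\ell\ge1$ there is a series $\Theta_\ell(dy,du)$, with $[\Theta_\ell](z_c)<\infty$, such that for all bounded $\psi$*
$$\partial_\psi\Phi_{\le\ell}(dy)=\int\Theta_\ell(dy,du)\,R\psi(u).\tag{23}$$
*Also $\partial[\Phi_{>\ell}]\ll\chi w^{(\ell)}$, where $w^{(\ell)}\gg0$ and $w^{(\ell)}(z_c)\to0$.*

*The total masses $a_\ell$ of $\Theta_\ell$ at $\lambda\equiv z_c$ converge to some $a>0$. Part 1 of Theorem 2.5 holds with this $a$ and with $v=d^{-1}\int|y|^2\Phi_{z_c}(dy)$.*

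PROOF. Expand the differences in the factors $\Delta$. Then $\Phi_{\le\ell}$ is a finite signed sum of integrals of products of at most $\ell$ step weights $p^g$. Each $g$ is a product of at most $\ell$ factors $1-sf_u$. By (10) and (16),
$$\partial_\psi p^g(x;s,y)=p^g(x;s,y)\int\Psi^{g(1-sf_x)}(y,du)\,R\psi(u).$$
The product rule now gives (23). The norm of $\Theta_\ell$ at $z_c$ is finite, because $[p^g]\le2D(y-x)$ and $[\Psi^{g(1-sf_x)}]\le1+C(\ell+1)$ there.

In the proof of Lemma 3.2, exactly $2N-1$ of the factors $R$ in $\Lambda_N$ arise from pieces of $\gamma_1,\dots,\gamma_N$. Expand each of them as $\sum_lR_l$. This splits the ladders into terms $\Lambda_\iota$ indexed by $\iota=(N,l_1,\dots,l_{2N-1})$. The terms with $N+1+\sum_jl_j>\ell$ dominate $[\Phi_{>\ell}]$.

By the last two bounds in (8), the differentiation leading to (21) can be done term by term. It gives $\partial\Lambda_\iota(\mathbb S)\ll\chi w_\iota$, with $w_\iota\gg0$ and $\sum_\iota w_\iota\ll w$. Let $w^{(\ell)}$ be the sum of the $w_\iota$ with $N+1+\sum_jl_j>\ell$. Then $w^{(\ell)}(z_c)$ is the tail of a convergent sum.

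Taking $\psi=1$, we find
$$\limsup_{z\uparrow z_c}\bigl|\chi^{-1}\partial\hat\Phi_z(0)-a_\ell\bigr|\le w^{(\ell)}(z_c).$$
So $\chi^{-1}\partial\hat\Phi_z(0)$ and $a_\ell$ have a common finite limit $a$. It satisfies $a\ge\alpha(z_c)-w(z_c)\ge e^{-1}-C\varepsilon^{2/3}>0$. By (22),
$$\partial(\chi^{-2})=-2\chi^{-1}\partial\hat\Phi_z(0),\tag{24}$$
and hence $\chi^{-2}\sim2a(1-z/z_c)$.

By (18), symmetry and dominated convergence, $\hat\Phi_z(0)-\hat\Phi_z(k)=(v/2+o(1))|k|^2$ as $z\uparrow z_c$ and $k\to0$. The last bound in (22) shows that $v>0$. This proves part 1. □

We turn to the $r$-point functions. Fix wave vectors $k_i$, and put
$$z_n=z_ce^{-1/n},\qquad\kappa_i=\frac{k_i}{\sigma n^{1/4}},\qquad\kappa_I=\sum_{i\in I}\kappa_i,\qquad\partial_I=\prod_{i\in I}\partial_{\phi_{\kappa_i}}.$$
For $j\in I$, define at $\lambda\equiv z$
$$\tau_I=\partial_{I\setminus\{j\}}R\phi_{\kappa_j}(0),\qquad\hat\Phi^J(\kappa)=\int e^{i\kappa\cdot y}\,\partial_J\Phi(dy).$$
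Then $\tau_{\{j\}}=\hat R_z(\kappa_j)$. For $|I|\ge2$ we have $\tau_I=\partial_I\log H(0)$, which does not depend on $j$. Evaluating at $y$ instead of $0$ multiplies $\tau_I$ by $e^{i\kappa_I\cdot y}$.

Differentiating $R=\delta+\Phi R$ gives, for $|I|\ge2$,
$$\tau_I=\hat R_z(\kappa_I)\sum_{\varnothing\ne J\subset I\setminus\{j\}}\hat\Phi^J(\kappa_{I\setminus J})\,\tau_{I\setminus J}.\tag{25}$$
Differentiating $\partial_\psi\varrho=\varrho R\psi$ gives
$$\partial_I\varrho(0)=\rho(z)\sum_{\mathcal P}\prod_{J\in\mathcal P}\tau_J,\tag{26}$$
where $\mathcal P$ runs over the partitions of $I$. Both identities hold for complex $|z|<z_c$. Their link with $\mu_n$ is that, by (6),
$$h_n(t):=\int e^{(it-1)X(1)}\prod_{i\in I}X(\phi_{k_i})\,d\mu_n=\frac{\sqrt a}{\rho_c}\,n^{1/2-|I|}\,\partial_I\varrho(0)\Big|_{\lambda\equiv z_ne^{it/n}}.\tag{27}$$

LEMMA 3.6. *For every nonempty $I$ we have $h_n(0)\to M_I$. Part 2 of Theorem 2.5 holds.*

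PROOF. All quantities are evaluated at $z_n$. For a power series $F\gg0$,
$$\partial^qF(z_n)\le C_qn^qF(z_{2n}).$$
If in addition $F(z_c)<\infty$ and $q\ge1$, then $\partial^qF(z_n)=o(n^q)$ by dominated convergence. In particular, Lemma 3.5 gives
$$|\tau_J|\le\partial^{|J|-1}\chi(z_n)\le Cn^{|J|-1/2}.$$

We claim that, for nonempty $J$ and $\kappa\to0$,
$$\hat\Phi^J(\kappa)=a\,\tau_J+o(n^{|J|-1/2}).\tag{28}$$
The contribution of $\Phi_{>\ell}$ is at most $\partial^{|J|}[\Phi_{>\ell}](z_n)\le Cw^{(\ell)}(z_c)\,n^{|J|-1/2}$, with $C$ independent of $\ell$. Choose $j\in J$. By (23), the contribution of $\Phi_{\le\ell}$ is
$$\sum_{J'\subset J\setminus\{j\}}\tau_{J\setminus J'}\int e^{i\kappa\cdot y+i\kappa_{J\setminus J'}\cdot u}\,\partial_{J'}\Theta_\ell(dy,du).$$
For $J'=\varnothing$ the integral tends to $a_\ell$. For $J'\ne\varnothing$ it is $o(n^{|J'|})$, since $[\Theta_\ell](z_c)<\infty$. Letting $n\to\infty$ and then $\ell\to\infty$ proves (28).

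By part 1 and the choice of $\sigma$,
$$\hat R_{z_n}(\kappa_I)\sim\sqrt{n/a}\,\bigl(\sqrt2+\tfrac12|k_I|^2\bigr)^{-1}.$$
Insert this and (28) into (25), and compare with (2). Induction on $|I|$ gives $\sqrt a\,n^{1/2-|I|}\tau_I\to M_I$. In (26), partitions with two or more blocks contribute $O(n^{|I|-1})$. Hence $h_n(0)\to M_I$.

Now size-bias, as in the proof of Proposition 2.3 of [15]. Put $\nu_n=X(1)e^{-X(1)}\mu_n$ and $\nu=X(1)e^{-X(1)}\mathbb M$. The factor $X(1)$ is one more index with wave vector zero. So every moment required by (HP) converges, including the total mass. By (1), $\int e^{X(1)/2}d\nu<\infty$. Thus $\nu_n\to\nu$ weakly. □

For a power series $F$, write $F_m$ for the coefficient of $\zeta^m$ in $F(z_c\zeta)$.

LEMMA 3.7. *For $|\zeta|\le1$ we have $|1-\hat\Phi_{z_c\zeta}(0)|\ge c|1-\zeta|^{1/2}$. Moreover $\chi_m\le C(m+1)^{-1/2}$.*

PROOF. First let $\zeta\in(0,1)$. Then $\zeta/e\le\alpha\le2\zeta$ and $w\le C\varepsilon^{2/3}\zeta$. Since $|\chi^{-1}\partial\hat\Phi(0)-\alpha|\le w$, integrating (24) gives $\chi^{-2}\asymp1-\zeta$. Integrating $\partial\alpha=\alpha\chi$ then gives $\sum_m\alpha_m(1-\zeta^m)\asymp\sqrt{1-\zeta}$. The constants here are absolute. Consequently
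$$G(h):=\sum_m\alpha_m\min(1,mh)$$
satisfies $G(h)\le C\sqrt h$ for all $h>0$, and $G(h)\ge c\sqrt h$ for $h\le1$.

For $N,b\ge1$, the terms of $G(1/N)$ with $m\notin[N/b,bN]$ sum to at most
$$b^{-1}G(b/N)+G(1/(bN))\le C(bN)^{-1/2}.$$
So for a large absolute constant $b$,
$$\sum_{N/b\le m\le bN}\alpha_m\ge cN^{-1/2}\qquad(N\ge1).\tag{29}$$

Now let $\zeta=|\zeta|e^{i\theta}$ with $|\theta|\le\pi$. The sum $\Sigma=\sum_m\alpha_m(1-\operatorname{Re}\zeta^m)$ has nonnegative terms, and $\Sigma\ge c\sqrt{1-|\zeta|}$. If $0<|\theta|\le1/b$, use (29) with $N=1/(b|\theta|)$. For those $m$ we have $b^{-2}\le m|\theta|\le1$, so $\Sigma\ge c\sqrt{|\theta|}$. If $|\theta|>1/b$, the term $m=1$ gives $\Sigma\ge c$. In all cases $\Sigma\ge c\sqrt h$, where $h=|1-\zeta|$.

Next, $\partial\alpha=\alpha\chi$ and $\alpha_1\ge1/e$ imply $\chi_l\le e(l+1)\alpha_{l+1}$. Using $\partial[\Pi]\ll\chi w$ and $w_0=0$, we obtain
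$$\sum_m[\Pi]_m|1-\zeta^m|\le2\sum_{j\ge1}w_j\sum_{l\ge0}\chi_l\min\Bigl(\frac1{l+1},h\Bigr)\le2e\,w(z_c)\,G(h)\le C\varepsilon^{2/3}\sqrt h.$$
Since $1-\hat\Phi_{z_c\zeta}(0)=\hat\Phi_{z_c}(0)-\hat\Phi_{z_c\zeta}(0)$, its real part is at least $(c-C\varepsilon^{2/3})\sqrt h$. This is the first assertion.

Thus $|\chi(z_c\zeta)|\le C|1-\zeta|^{-1/2}$ in the open disc. Cauchy's formula on the circle $|\zeta|=e^{-1/(m+1)}$ gives $(\chi^3)_m\le C\sqrt{m+1}$. By (12), $m\chi_m\le\alpha(z_c)\max_{j\le m}(\chi^3)_j$, which proves the second assertion. □

LEMMA 3.8. *If $|I|\ge3$, then for all $n\ge1$ and $t_0\ge1$,*
$$\int_{t_0\le|t|\le\pi n}|h_n(t)|\,dt\le Ct_0^{-1/6}.$$

PROOF. Evaluate at $z=z_ne^{it/n}$ and substitute (25) repeatedly into (26). By (27), $h_n$ is then a finite sum of products of the functions
$$n^{-1/2}\hat R_z(\kappa)\qquad\text{and}\qquad n^{1/2-|J|}\hat\Phi^J(\kappa),$$
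with bounded coefficients and with $|\kappa|\le Cn^{-1/4}$. To check the powers of $n$, note that each term of $\tau_J$ has $q+1$ factors $\hat R$ and $q$ factors $\hat\Phi^{J_l}$, for some $q\ge0$, with $\sum_l|J_l|=|J|-1$.

Since $|I|\ge3$, every product has at least three factors, one of which is of the first kind. By Hölder's inequality, it suffices to show that all factors are bounded in $L^\infty$ and in $L^3([-\pi n,\pi n])$, and that those of the first kind are at most $C(1+|t|)^{-1/2}$.

For the first kind, $|\hat R_z(\kappa)|\le\chi(z_n)\le C\sqrt n$. Also, by Lemma 3.7 and (18),
$$|1-\hat\Phi_z(\kappa)|\ge c\sqrt{|t|/n}-C|\kappa|^2\ge\bigl(c\sqrt{|t|}-C\bigr)n^{-1/2}.$$
Together these give the required decay.

For the second kind, $\hat\Phi^J(\kappa)=\sum_mc_me^{imt/n}$. Since $\partial[\Phi]\ll(\alpha+w)\chi$,
$$|c_m|\le m^{|J|}[\Phi]_me^{-m/n}\le Cn^{|J|-1}e^{-m/(2n)}\bigl((\alpha+w)\chi\bigr)_m.$$
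The coefficients $(\alpha+w)_m$ are summable. Young's inequality and Lemma 3.7 therefore give
$$\|(c_m)\|_1\le Cn^{|J|-1/2},\qquad\|(c_m)\|_{3/2}\le Cn^{|J|-5/6}.$$
The first of these is the $L^\infty$ bound. By the second and the Hausdorff–Young inequality, the $L^3(dt)$ norm is at most $Cn^{1/3}n^{|J|-5/6}=Cn^{|J|-1/2}$. □

PROOF OF THEOREM 2.5. Only part 3 remains. Given wave vectors, adjoin three more equal to zero, and let $I$ index them all. This does not change $\prod_iX^n(\phi_{k_i})$ under $\mathbb P_n$, where $X^n(1)=1$.

The function $h_n(t)$ is the $\nu_n$-integral of a continuous function bounded by a power of $X(1)$. All moments of $X(1)$ under $\nu_n$ converge. So Lemma 3.6 and uniform integrability give, boundedly in $t$,
$$h_n(t)\to h(t):=\int e^{(it-1)X(1)}\prod_{i\in I}X(\phi_{k_i})\,d\mathbb M=\int_0^\infty e^{its}q(s)\,ds.$$
Here, by (1),
$$q(s)=\frac{s^{|I|}e^{-s}}{\sqrt{2\pi s^3}}\;\mathbb E\Bigl[\prod_{i\in I}\mathcal I(\phi_{s^{1/4}k_i})\Bigr].$$
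The function $q$, extended by zero, is continuous and integrable. By Lemma 3.8 and Fatou's lemma, $h$ is integrable. Lemma 3.8 and Fourier inversion now give
$$\frac1{2\pi}\int_{-\pi n}^{\pi n}e^{-it}h_n(t)\,dt\to q(1).$$
The integral on the left selects the term $m=n$ of $\mu_n$ and multiplies it by $n$. Thus
$$\frac{\sqrt a}{\rho_c}\,n^{5/2}|b_n|z_c^n\;\mathbb E_n\Bigl[\prod_{i\in I}X^n(\phi_{k_i})\Bigr]\to\frac1{\sqrt{2\pi}}\,\mathbb E\Bigl[\prod_{i\in I}\mathcal I(\phi_{k_i})\Bigr].$$
Taking all $k_i=0$ proves (3). Dividing by that case shows that the $r$-point functions of $X^n$ under $\mathbb P_n$ converge to those of $\mathcal I$. Since $\mathcal I(1)=1$, a second application of (HP) finishes the proof. □

**4. Applications of Theorem 2.5.** It remains to check Assumption 2.4 for the three gases, and to translate the conclusion for polymers and animals. In case (c) we first rescale space so that $U$ is supported in the unit ball.

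LEMMA 4.1. *In cases* (a) *and* (b) *of Proposition 2.2, condition* (4) *holds with $c_0$ independent of $d$, and with $\varepsilon\to0$ as $d\to\infty$. In case* (c) *it holds with $c_0$ independent of $\beta\le1$, and with $\varepsilon\to0$ as $\beta\to0$.*

PROOF. We start with the first inequality in (4). In case (b),
$$1-\hat D(k)=\frac2{2d+1}\sum_j(1-\cos k_j)\ge\frac{4|k|^2}{3\pi^2d}.$$

In case (a), $\hat D(k)=\mathbb E\cos(tY)$, where $t=|k|/\sqrt d$ and $Y/\sqrt d$ is a coordinate of a uniform point in the unit ball. The density of $Y$ is at most $1$, and $\mathbb EY^2\le1$. For $t>0$, the set of $y\in[-2,2]$ such that $ty$ is within $\min(1,t)/12$ of $2\pi\mathbb Z$ has length at most $1/2$. So with probability at least $1/4$, the distance from $tY$ to $2\pi\mathbb Z$ is at least $\min(1,t)/12$. This gives $1-\hat D\ge c\min(1,t^2)$ with an absolute constant $c$.

In case (c), $D\ge cU$ for $\beta\le1$. Hence $1-\hat D(k)\ge c\int(1-\cos k\cdot x)U(x)\,dx\ge c_0\omega(k)$.

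For the second inequality, the unit ball has volume at most $(2\pi e/d)^{d/2}$. Polar coordinates therefore give, for $d\ge7$,
$$V\int_{|k|^2<d}\omega^{-3}\,dk\le7V\Bigl(\frac e{2\pi}\Bigr)^{d/2}.$$
This tends to zero in all three cases. It remains to bound $V\int|\hat D|^3dk$.

In case (c) this is at most $V^{-1}\int f^2\le\beta\|U\|_\infty$. In cases (a) and (b) we have $V\int\hat D^2dk=1$, so the Cauchy–Schwarz inequality gives
$$\Bigl(V\int|\hat D|^3dk\Bigr)^2\le V\int\hat D^4dk=\mathbb P\bigl(|\xi_1+\xi_2+\xi_3|\le1\bigr),$$
where the $\xi_i$ are independent with density $D$. As $d\to\infty$ we have $|\xi_i|\to1$ in probability, and $\mathbb E(\xi_1\cdot\xi_2)^2\le1/d$. Hence $|\xi_1+\xi_2+\xi_3|^2\to3$ in probability, and the right side tends to zero. □

PROOF OF PROPOSITION 2.2. Combine Lemma 4.1 with part 3 of Theorem 2.5, recalling that $\varepsilon_0$ does not depend on $d$. □

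PROOF OF PROPOSITION 2.3. The dimensional reduction theorem of [5] states that the pressure of hard spheres in $\mathbb R^d$ at activity $\zeta$ equals $-2\pi\sum_nv_n(-\zeta/2\pi)^n/n!$. Thus $v_n/n!=(2\pi)^{n-1}|b_n|$, and part 1 follows from (3).

For part 2 we use the correspondence of Dhar [9] and Viennot [24]. A *heap* is a finite partially ordered set labeled by points of $\mathbb Z^d$, taken up to isomorphism. Elements whose labels are at distance at most one must be comparable, and these relations must generate the order.

By the inversion formula of [24], the heaps whose minimal elements all have label $0$ have generating function $\Xi(\lambda1_{\{0\}^c})/\Xi(\lambda)$, where an element labeled $x$ has weight $\lambda(x)$. In case (b),
$$\Xi(\lambda)=\Xi(\lambda1_{\{0\}^c})-\lambda(0)\,\Xi((1-f_0)\lambda).$$
So the nonempty heaps of this kind, called *pyramids*, have generating function $\varrho(0)$.

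Give the minimal element of a pyramid height $0$. Recursively, give any other element, with label $x$, the least height of the same parity as $\sum_jx_j$ that exceeds the heights of all smaller elements with labels within distance one of $x$. The pairs (label, height) form a directed animal. Conversely, in a directed animal, distinct sites at spatial distance at most one have different heights, and ordering such sites by height generates a pyramid. These two maps are inverse to each other and preserve the labels.

By (6), there are therefore $n|b_n|$ directed animals with $n$ sites. Moreover, the spatial coordinates of a uniform one, counted with multiplicity, have the law of $\{x_1,\dots,x_n\}$ under $\mathbb P_n$. Proposition 2.2(b) completes the proof. □
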